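\documentclass{amsart}

\usepackage[a4paper, margin=3cm]{geometry}
\usepackage{amsfonts,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\sph}{\mathbb{S}}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\pp}{\mathcal{P}}
\newcommand{\nk}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\ptl}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\sg}{\sigma}
\newcommand{\Om}{\Omega}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\cp}{Cap}
\DeclareMathOperator{\hess}{Hess}

\numberwithin{equation}{section}

\begin{document}

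\title[Realization of Choquet simplices]{Realization of all Choquet simplices by harmonic functions on Cartan--Hadamard manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{31C12, 31C35, 46A55, 53C21, 58J65}
\keywords{Cartan--Hadamard manifolds, Martin boundary, Choquet simplex, equilibrium potential}

\begin{abstract}
We determine which convex sets arise as the set of normalized positive harmonic functions of a Cartan--Hadamard manifold satisfying an upper curvature bound. In every dimension $n\ge 4$, and under any radial bound $\sec\le-\kappa(r)$, they are exactly the metrizable Choquet simplices, and the constant function may occupy any point of the simplex. The same is true in dimension three under the bound $\sec\le -c/(1+r)^2$. As a consequence, every Polish space with a Borel probability measure is the minimal Martin boundary, with its harmonic measure, of a four-dimensional Cartan--Hadamard manifold with $\sec\le-1$. In particular, the spaces of bounded and of positive harmonic functions can have any finite dimensions $1\le b\le d$.
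\end{abstract}

\maketitle

\section{Introduction}

The positive harmonic functions of a connected Riemannian manifold $M$, with base point $o$, are described by the compact convex set
\[
\pp(M)=\{u\in C^\infty(M): \Delta u=0,\ u>0,\ u(o)=1\},
\]
with the topology of locally uniform convergence. When $M$ is hyperbolic, that is, when some compact set has positive capacity, the extreme points of $\pp(M)$ form the minimal Martin boundary.

In electrostatic terms, $\pp(M)$ records what a distant observer can learn about a charged conductor. In Euclidean space it is a point, and only the total charge is seen to leading order. In hyperbolic space each direction at infinity gives a different measurement. We refer to Grigor'yan \cite{Gri} for these notions.

An upper bound on the sectional curvature is enough to estimate capacities from below. Hurtado, Palmer and Ritor\'e \cite{HPR} proved a sharp estimate of this kind for convex bodies in a Cartan--Hadamard manifold, and recovered from it the hyperbolicity of such manifolds in dimension $n\ge3$. The next problem is to find what an upper curvature bound says about $\pp(M)$. Greene and Wu \cite{GW} conjectured that the bound $\sec\le -c/r^2$, outside a compact set, produces non-constant bounded harmonic functions; see \cite[Conjecture~1.2]{ATU}. Here $r$ is the distance to $o$.

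For a surface satisfying this bound, uniformization shows that $\pp(M)$ is the set of probability measures on a circle; see \cite{Neel}. If the curvature lies between two negative constants, Anderson \cite{And} and Sullivan \cite{Sul} solved the Dirichlet problem at infinity, and Anderson and Schoen \cite{AS} identified $\pp(M)$ with the probability measures on $\sph^{n-1}$. The lower bound needed for the Dirichlet problem can be relaxed \cite{Hsu}, but Ancona \cite{Anc} and Borb\'ely \cite{Bor} showed that it cannot be removed. Their manifolds still carry many bounded harmonic functions, and Arnaudon, Thalmaier and Ulsamer \cite{ATU} computed the Poisson boundary of the second one. For holomorphic functions, a K\"ahler manifold with $\sec\le-1$ and the Liouville property has been obtained recently in \cite{OA}.

On any manifold, $\pp(M)$ is a metrizable Choquet simplex. In this paper we show that upper curvature bounds impose no other restriction. In Theorem~\ref{thm:main} we obtain
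\begin{quote}
{\it Let $n\ge3$ and let $\kappa:[0,\infty)\to(0,\infty)$ be continuous, with $r^2\kappa(r)$ bounded if $n=3$. For every metrizable Choquet simplex $\Sigma$ and every $\sg_0\in\Sigma$, there are a Cartan--Hadamard manifold $M^n$ with $\sec<-\kappa(r)$ and an affine homeomorphism $\Sigma\to\pp(M)$ taking $\sg_0$ to the constant $1$.}
\end{quote}
The result is false for $n=2$, and it is false for pinched negative curvature, by the theorems just recalled. The case $n=3$ with a stronger bound, such as $\sec\le-1$, is not settled here.

It follows that the ordered space of positive harmonic functions of any Riemannian manifold can be found on a Cartan--Hadamard four-manifold with $\sec<-1$. For the Martin boundary we get, in Corollary~\ref{cor:polish},
\begin{quote}
{\it Let $n$ and $\kappa$ be as above. Every Polish space with a Borel probability measure is the minimal Martin boundary, with its harmonic measure, of a Cartan--Hadamard manifold $M^n$ with $\sec<-\kappa(r)$.}
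\end{quote}
So this boundary may be a finite set, a Cantor set, the irrationals, or the Hilbert cube. When the measure is a Dirac mass, the manifold contradicts the conjecture of Greene and Wu.

We build the metric on larger and larger balls. Each step imposes one linear inequality on all positive harmonic functions, while a prescribed finite family of them survives with a small error. To do so we foliate most of the boundary sphere by arcs, and extend the metric so that Brownian motion remembers its arc but not its position on the arc. The arcs are chosen so that the prescribed functions are weakly close to functions constant along them.

Several ingredients have precedents. The use of a convex warping function to create a large lateral drift comes from \cite{Anc}, \cite{Bor} and \cite{ATU}; for $n\ge4$ we make two such drifts compete. Arguments with crossing planar paths appear in \cite{Neel} and \cite{BCG}. The rapid twisting of the arcs is in the spirit of Anosov and Katok \cite{AK}. Realizing a simplex through finite-dimensional approximations is a familiar scheme in dynamics \cite{Dow}.

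The paper has three further sections. Section~2 collects the facts on simplices and curvature that we need, and constructs the foliation. In Section~3 we construct the metric and prove Theorem~\ref{thm:main}. Section~4 contains the consequences for Martin boundaries and equilibrium potentials.

\section{Preliminaries}

A non-empty compact convex set $\Sigma$ in a locally convex space is a \emph{Choquet simplex} if the cone with base $\Sigma$ is a lattice. For metrizable $\Sigma$ this means that each point is the barycenter of a unique probability measure on the extreme points \cite{Phe}. The set $\pp(M)$ is compact and metrizable by Harnack's inequality. It is a simplex because two non-negative harmonic functions have a greatest harmonic minorant.

We shall use the following theorem of Lazar and Lindenstrauss \cite[\S~5]{LL}: \emph{every metrizable Choquet simplex is affinely homeomorphic to the inverse limit of a sequence of finite-dimensional simplices $\Sigma_j$ under surjective affine maps $\pi_j:\Sigma_{j+1}\to\Sigma_j$.}

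Fix $n$ and $\kappa$ as in the introduction, and write $S=\sph^{n-1}$. A smooth metric on the closed ball $\bar B_R\subset\rr^n$ with center $o$ is \emph{admissible} if it has the form $dr^2+g_r$ in polar coordinates and $\sec<-\kappa(r)$. Then $r$ is the distance to $o$, and the second fundamental form $\II=\frac12g_r'$ of the spheres is positive definite. We denote by $\pp(\bar B_R)$ the set of harmonic functions that are smooth and positive on $\bar B_R$ and equal to $1$ at $o$.

For a metric $dr^2+g_r$, each tangent plane has an orthonormal basis $\cos t\,\ptl_r+\sin t\,X$, $Y$, with $X$, $Y$ orthonormal and tangent to $S$. Minus its curvature is
\begin{equation}\label{eq:sec}
\cA\cos^2t+2\,\cC\sin t\cos t+\cB\sin^2t,
\end{equation}
where, by the Riccati, Gauss and Codazzi equations,
\begin{align*}
\cA&=\tfrac12g_r''(Y,Y)-|\II(Y,\cdot)|^2,\\
\cB&=\II(X,X)\,\II(Y,Y)-\II(X,Y)^2-R^{g_r}(X,Y,Y,X),\\
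\pm\,\cC&=(\nabla_X\II)(Y,Y)-(\nabla_Y\II)(X,Y).
\end{align*}

Let $T=(\rr/\mathbb{Z})^{n-2}$. A \emph{neck} is an embedding of $[-5,5]\times T$ in $S$. We use its coordinates $(x,y)$ and put $\nk=(-\frac12,\frac12)\times T$. Given $m$, we divide $[-\frac12,\frac12]$ into consecutive intervals $I_1,\dots,I_m$ of length $1/m$, and we set $I_{-1}=I_0=[-1,-\frac34]$ and $I_{m+1}=I_{m+2}=[\frac34,1]$. A smooth measure and its density are denoted by the same letter, and $\alpha(v)=\int v\,d\alpha$.

\begin{lem}\label{lem:neck}
Let $v_i$ be finitely many positive smooth functions on $S$ with $\sum p_iv_i=1$, where $p_i\ge0$ and $\sum p_i=1$. Let $\alpha$, $\beta$ be smooth positive measures with $\beta(v_i)<\alpha(v_i)$ for all $i$. Let $\mathcal{T}$ be a finite family of smooth positive measures, and $\eps>0$. Then there are a neck, an integer $m\ge10$, and positive smooth functions $\theta_i$ on $S$ such that
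\begin{enumerate}
\item $\sum p_i\theta_i=1$, on the neck $\theta_i$ depends only on $y$, and $|\omega(\theta_i-v_i)|<\eps$ for $\omega\in\mathcal{T}$;
\item $\beta\le2\alpha$ on $S\setminus\nk$;
\item $\int_{I_j}\beta(x,y)\,dx\le2\int_{I_{j\pm2}}\alpha(x,y)\,dx$ for all $y\in T$, $1\le j\le m$, and both signs.
\end{enumerate}
\end{lem}

\begin{proof}
For small $s>0$, the functions $u_i=(p_i+s)\,v_i/(1+s\sum_l v_l)$ form a positive partition of unity with $\beta(u_i)<\alpha(u_i)$. It is enough to obtain (2) and (3) together with a positive smooth partition of unity $\Theta_i$, depending only on $y$ on the neck, for which the numbers $\omega(\Theta_i-u_i)$ are as small as we wish. Indeed, if $s$ is small, (1) then holds for
\[
\theta_i=\frac{\Theta_i}{p_i+s}+s\sum_l\frac{\Theta_l}{p_l+s}.
\]

Choose on $T$ a positive smooth partition of unity $\Theta_i$, and positive smooth probability densities $\rho_i$, with $\int\Theta_i\rho_i$ very close to $1$. Since $\beta(1)<\alpha(1)$, there are arbitrarily small discs $D\subset S$ on which $\beta<2\alpha$. The torus $T$ embeds in $\rr^{n-1}$, so necks exist. After composing with a conformal map of $S$ we may assume $S\setminus\nk\subset D$. For $\omega\in\mathcal{T}\cup\{\alpha,\beta\}$ put $\omega_i=\int_\nk u_i\,d\omega$. We take $D$ so small that all $\omega(D)$ are negligible and $\beta_i<\alpha_i$. Then we fix $m\ge10$ with
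\begin{equation}\label{eq:m}
\frac1m\max\sum_i\beta_i\rho_i\le\frac14\min_{3/4\le|x|\le1}\alpha .
\end{equation}

There are compactly supported diffeomorphisms $G_l$ of $\nk$ such that, for all these $\omega$,
\begin{equation}\label{eq:weak}
(G_l)_*(\omega|_\nk)\longrightarrow\sum_i\omega_i\,\rho_i(y)\,dx\,dy\qquad\text{weakly.}
\end{equation}
To see this, divide $\nk$ into small cubes $Q_e$ with centers $z_e$. Slice $Q_e$ into boxes $Q_{ef}$ of relative volume $\sum_iu_i(z_e)\int_{Q_f}\rho_i$, and shrink the boxes slightly so that their closures are disjoint and lie in $\nk$. As $\nk$ is connected and of dimension at least two, some compactly supported diffeomorphism carries each $Q_{ef}$ into $Q_f$. Letting the mesh and the discarded volume tend to zero gives \eqref{eq:weak}.

Next choose a torus $T'$ and a smooth map $\xi:T'\to\rr^{n-2}$, of very small size, which sends the Haar measure to a continuous density $\varrho$. For instance, each component can be a small multiple of a sum of three sines in independent variables. Let $t\mapsto t\mathbf{e}$ be a dense linear flow on $T'$. Reparametrizing the neck by $(x,y)\mapsto(x,y+\xi(\tau x\mathbf{e}))$ changes a density $f$ into $f(x,y+\xi(\tau x\mathbf{e}))$. By Weyl's equidistribution theorem,
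\[
\int_{I_j}f(x,y+\xi(\tau x\mathbf{e}))\,dx\longrightarrow\int_{I_j}\int f(x,y+z)\,\varrho(z)\,dz\,dx\qquad(\tau\to\infty),
\]
uniformly in $y$. For $f=(G_l)_*\omega$, $1\le j\le m$ and large $l$, the right side is uniformly close to $\frac1m\sum_i\omega_i\int\rho_i(y+z)\varrho(z)\,dz$, by \eqref{eq:weak} and the uniform continuity of $\varrho$.

We change the coordinates of the neck first by $G_l$ and then by this twist, with $l$ and then $\tau$ large. The set $\nk$ is unchanged, so (2) holds. Property (3) follows from $\beta_i<\alpha_i$ when $1\le j\pm2\le m$, and from \eqref{eq:m} otherwise. Finally, extend the functions $\Theta_i(y)$ to a positive partition of unity on $S$. Since $\xi$ and $\omega(D)$ are small, $\omega(\Theta_i)$ is close to $\sum_e\omega_e\int\Theta_i\rho_e$, and hence to $\omega(u_i)$.
\end{proof}

\section{Main results}

\begin{thm}\label{thm:main}
Let $n\ge3$ and let $\kappa:[0,\infty)\to(0,\infty)$ be continuous, with $r^2\kappa(r)$ bounded if $n=3$. Let $\Sigma$ be a compact convex set and $\sg_0\in\Sigma$. The following are equivalent:
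\begin{enumerate}
\item $\Sigma$ is a metrizable Choquet simplex.
\item There are a Cartan--Hadamard manifold $M^n$ with $\sec<-\kappa(r)$ and an affine homeomorphism $\Phi:\Sigma\to\pp(M)$ with $\Phi(\sg_0)=1$.
\end{enumerate}
Moreover, $M$ can be chosen to extend any given admissible ball.
\end{thm}

The theorem will be obtained by iterating the next result. It is essential that $C_0$ does not depend on the data.

\begin{prop}\label{prop:step}
There is a constant $C_0=C_0(n,\kappa)\ge1$ with the following property. Let $\bar B_R$ be admissible, $\Sigma'$ a finite-dimensional simplex, $p\in\Sigma'$, and $\Phi:\Sigma'\to\pp(\bar B_R)$ an affine map with $\Phi(p)=1$. Let $\alpha$, $\beta$ be non-zero positive measures with finite support in $B_R$ such that $\beta(v)<\alpha(v)$ for all $v\in\Phi(\Sigma')$. Let $K\subset B_R$ be compact and $\eps>0$. Then the metric has an admissible extension to a ball $\bar B_{R'}$, $R'\ge R+1$, such that
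\begin{enumerate}
\item $\beta(u)\le C_0\,\alpha(u)$ for every positive harmonic function $u$ on $B_{R'}$;
\item there is an injective affine map $\Phi':\Sigma'\to\pp(\bar B_{R'})$ with $\Phi'(p)=1$ and $|\Phi'(\sg)-\Phi(\sg)|<\eps$ on $K$ for all $\sg\in\Sigma'$.
\end{enumerate}
\end{prop}

Its proof needs four lemmas. Until the end of that proof, $r$ denotes the distance to $\bar B_R$, and $\kappa$ stands for $\kappa(R+r)$.

Fix once and for all smooth functions $\psi_1\le9$ and $\psi_2\le20$ on $[-5,5]$ with
\[
\psi_1=x+5\ \text{ on }[-3,3],\quad\psi_1\le0\ \text{ for }|x|\ge4,\qquad
\psi_2=20\ \text{ on }[-4,4],\quad\psi_2\le0\ \text{ near }\pm5.
\]
Fix also $\ga\ge\max\{4,\,5\max|\psi_1''|\}$. If $n=3$ we require $\ga^2\ge8\sup_t t^2\kappa(t)$ and put $\chi=0$. If $n\ge4$ we take a smooth convex function $\chi$ on $[0,\infty)$ with $\chi(0)=0$ and $\chi'\ge3\sqrt{1+\kappa}$. For a large parameter $k$ let
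\[
a(r)=(kr)^\ga\exp\Big(\chi(r)-\frac1{kr}\Big),\qquad H=\frac{a'}{a}=\frac\ga r+\frac1{kr^2}+\chi'.
\]
The function $a$ vanishes to infinite order at $0$, and a direct computation gives
\begin{equation}\label{eq:a}
\frac{a''}{a}\ge\frac{H^2}{2}\ge4\kappa,\qquad \frac{a(s)}{a(r)}\ge\Big(\frac sr\Big)^\ga\ \ (s\ge r),\qquad a>1\text{ and }a''\ge k\ \ (r\ge1).
\end{equation}

Extend the given metric smoothly as $dr^2+g_r^0$ to $0\le r\le2r_0\le1$, keeping $\sec<-\kappa$ and $\II^0>0$. Let $\eta:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,r_0]$ and to $0$ on $[2r_0,\infty)$. Given any metric $h$ on $S$, the \emph{collar metric} is
\begin{equation}\label{eq:collar}
dr^2+g_r,\qquad g_r=\eta(r)\,g_r^0+a(r)^2h,\qquad r\ge0.
\end{equation}
It extends the metric of $\bar B_R$ smoothly. In the next two lemmas the constants do not depend on $k$.

\begin{lem}\label{lem:collar}
For large $k$, the collar metric has $\sec<-\kappa$.
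\end{lem}

\begin{proof}
Let $\delta>0$ be small, and consider first the region $a\le\delta$. There $r\le1/k$, $\eta=1$, $a'\ge ka$, and $\II=\II^0+aa'h$. We evaluate the curvature tensors of both metrics on a basis as in \eqref{eq:sec}, orthonormal for $dr^2+g^0_r$. Since $g_r\ge g^0_r$, norms of covectors are smaller for $g_r$. Using also $\II^0>0$, we get for small $\delta$ and large $k$
\begin{align*}
\cA-\cA^0&\ge\big(a'^2-Ca^2a'^2-Caa'\big)|Y|_h^2\ge a'^2/C,\\
\cB-\cB^0&\ge aa'/C,\qquad |\cC-\cC^0|\le Caa'.
\end{align*}
As $a'/a\ge k$, the difference of the two quadratic forms \eqref{eq:sec} is non-negative for large $k$. The squared area of the basis changes by a factor $1+O(\delta^2)$. So $\sec<-\kappa$ here if $\delta$ is small enough, and we fix such a $\delta$.

In the region $a\ge\delta$ we have $a'\ge k/C$, the metrics $a^{-2}g_r$ lie in a $C^2$-compact family, and $a^2h\le g_r\le(a^2+C')h$. Moreover $\II=aa'h+O(1)$ in $C^1$, and $\frac12g_r''=(aa''+a'^2)h+O(1)$. Hence, for a $g_r$-orthonormal pair $X$, $Y$,
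\[
\cA\ge\frac{aa''-C(1+H)}{a^2+C'},\qquad
\cB\ge\Big(\frac{aa'-C}{a^2+C'}\Big)^2-\frac C{a^2},\qquad
|\cC|\le C\,\frac{aa'+1}{a^3}.
\]
Put $H_0=aa'/(a^2+C')$, which is comparable to $H$. By \eqref{eq:a}, as $k\to\infty$ we have, uniformly, $\cA\ge(\frac12-o(1))H_0^2$, $\cB\ge(1-o(1))H_0^2$ and $\cC=o(H_0^2)$. So $\sec\le-H_0^2/3$. If $a^2\ge3C'$ then $H_0^2/3\ge H^2/6>\kappa$. Otherwise $r\le1$ and $H_0\ge k/C$.
\end{proof}

\begin{lem}\label{lem:transport}
Let $k$ be large and $\rho>0$. If $u$ is positive and harmonic on $\bar B_{R+\rho}$ for the collar metric, and $\omega\in C^2(S)$, then
\[
\bigg|\int_S\big(u(\rho,\cdot)-u(0,\cdot)\big)\,\omega\,dV_h\bigg|\le\frac Ck\,\|\omega\|_{C^2}\,u(o),
\]
where $C$ does not depend on $\rho$.
\end{lem}

\begin{proof}
Write $dV_{g_r}=J\,dV_h$ and put $W=\omega\int_r^\rho J^{-1}\,ds$. Then $J\,\ptl_rW=-\omega$, so that $\Delta W=\Delta_{g_r}W$. Green's formula gives
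\[
\int_S\big(u(\rho,\cdot)-u(0,\cdot)\big)\,\omega\,dV_h=\int_{\ptl B_R}W\,\ptl_ru\,dA-\int_0^\rho\!\!\int_Su\,J\,\Delta_{g_r}W\,dV_h\,dr.
\]
The metrics $(1+a)^{-2}g_r$ lie in a $C^2$-compact family. From \eqref{eq:a} we obtain
\[
\|W(r,\cdot)\|_{C^2}\le C\|\omega\|_{C^2}\int_r^\infty(1+a)^{1-n}\,ds\le C\|\omega\|_{C^2}\,(r+1/k)\,(1+a(r))^{1-n}.
\]
So $|J\Delta_{g_r}W|\le C\|\omega\|_{C^2}(r+1/k)(1+a)^{-2}$, whose integral over $r\ge0$ is at most $C\|\omega\|_{C^2}/k^2$. The boundary term equals $\int u\,\ptl_r\widetilde W\,dA$, where $\widetilde W$ is the harmonic extension of $W(0,\cdot)$ to $B_R$, and $|\ptl_r\widetilde W|\le C\|\omega\|_{C^2}/k$.

Thus the left side is at most $(C/k)\|\omega\|_{C^2}\max_{r\le\rho}\int u(r,\cdot)\,dV_h$ in absolute value. Taking $\omega=1$ and all radii up to $\rho$, we see that this maximum is at most $2\int u(0,\cdot)\,dV_h$. The last integral is at most $Cu(o)$, because the Poisson kernel of $B_R$ is positive.
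\end{proof}

From now on a neck is given, and $h=dx^2+|dy|^2$ on it. We modify the collar metric far out along the neck. Given $r_2>1$, take $r_3$ with $a(r_3)\ge100\,a(r_2)$, and set
\[
c=\frac1{20}\int_{r_3}^\infty a^{-2}\,ds,\qquad w(r)=\frac1c\int_r^\infty a^{-2}\,ds,\qquad\la_i=\psi_i(x)-w(r).
\]
Define $r_4$, $r_5$ by $w(r_4)=10$ and $w(r_5)=1$. Let $F_1$, $F_2$ be smooth functions with
\begin{equation}\label{eq:F}
F_i=0\ \text{ on }(-\infty,0],\qquad F_i'\ge0,\qquad F_i''+F_i'^2\ge0.
\end{equation}
If $n=3$ we take $F_2=0$. Put $h_i=a\,e^{F_i(\la_i)}$ for $i=1,2$, and $h_i=a$ for $i\ge3$. On the neck, for $1\le r\le\bar r$, we replace \eqref{eq:collar} by
\begin{equation}\label{eq:metric}
dr^2+a^2dx^2+\sum_{i=1}^{n-2}h_i(x,r)^2\,dy_i^2.
\end{equation}
Nothing changes for $r\le r_3$ or near $x=\pm5$. We shall take $\bar r=5/c$ if $n=3$, and $c$ small if $n\ge4$. In both cases $H\ge c\,|\psi_i''|$ for $r\le\bar r$ and the indices $i$ in use.

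The new metric is admissible. Indeed, in the base $g_B=dr^2+a^2dx^2$ one computes
\[
\hess\la_i+H\,(dr\otimes d\la_i+d\la_i\otimes dr)=(\psi_i''+H/c)\,dx^2,
\]
and therefore
\[
\frac{\hess h_i}{h_i}=\frac{\hess a}{a}+F_i'\,(\psi_i''+H/c)\,dx^2+(F_i''+F_i'^2)\,d\la_i^2\ge\frac{H^2}2\,g_B.
\]
For $i\ne j$ we have $\ptl_xh_i\,\ptl_xh_j=0$ and $\ptl_r\log h_i\ge H$, so $\langle\nabla\log h_i,\nabla\log h_j\rangle\ge H^2$. The curvature operator of the multiply warped product \eqref{eq:metric} is block diagonal, with blocks $-a''/a$, $-\hess h_i/h_i$ and $-\langle\nabla\log h_i,\nabla\log h_j\rangle$. Hence $\sec\le-H^2/2<-\kappa$.

For $|x|\le3$, the Laplacian acts on functions of $(x,r)$ as
\[
L=\ptl_r^2+a^{-2}\ptl_x^2+P\,(c\,\ptl_x+\ptl_r)+Q\,\ptl_r,\qquad
P=\frac{F_1'(\la_1)}{ca^2},\quad Q=(n-1)H+\frac{F_2'(\la_2)}{ca^2}.
\]
Note that $P=0$ for $r\le r_4$. On the whole shell $1\le r\le\bar r$ we have $\Delta r\ge2H$, so that
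\begin{equation}\label{eq:super}
\Delta(1/a)\le-a''/a^2\le-k\,a^{-2}.
\end{equation}
Let $X_t$ be the planar diffusion with generator $L$, stopped on leaving $(-3,3)\times(1,\bar r)$. By \eqref{eq:super}, if it starts at level $r$, then
\begin{equation}\label{eq:basic}
\ee\int a^{-2}(X_t)\,dt\le\frac1k,\qquad\mathbb{P}(X\text{ reaches the level }r')\le\frac{a(r')}{a(r)}\quad(r'<r).
\end{equation}
Below we apply Dynkin's formula also to $C^{1,1}$ functions, which is justified by smoothing.

\begin{lem}\label{lem:funnel}
There is $C_1=C_1(\ga)\ge1$ with the following property. Given $k\ge10^4$, $r_2>1$ and $M_0>0$, we can choose $r_3$, $\bar r$, $F_1$, $F_2$ as above, a piecewise smooth Jordan domain $\Om\subset(-3,3)\times(1,\bar r-\frac12)$ which agrees with this rectangle for $r\le r_4$, and a closed arc $\Gamma\subset\ptl\Om\cap\{r>r_4\}$, such that
\begin{enumerate}
\item from any point $(x,r_4)$ with $|x|\le\frac{11}{10}$, the diffusion leaves $\Om\cap\{r>r_2\}$ through $\Gamma$ with probability at least $3/4$;
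\item $\max_\Gamma U\le C_1\min_\Gamma U$ whenever $U>0$ and $|LU|\le M_0a^{-2}U$ on $(-3,3)\times(1,\bar r)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\zeta$ be a smooth non-decreasing function, equal to $0$ for $\la\le0$, to $e^{-1/\la}$ for small $\la>0$, and to $1$ for $\la\ge1$. A large parameter $N$ will be chosen last.

\smallskip
\emph{The case $n\ge4$.} Here $H\ge3$, so $r_5\le r_3+1$. Take $r_3$ so large that $c\le1$, $c|\psi_i''|\le3$ and $\int_{r_3}^\infty a^{-1}\le1$. Choose $r_*>r_3+17/c$ with $A=a(r_*)>4/c$, and put $\bar r=r_*+1$, $w_*=w(r_*)$. These choices allow us to find a smooth function $d$ on $[r_3,\bar r]$ with
\[
d(r_3)=4,\quad d(r_*)=0,\quad d'(r_*)=-1/A,\quad\min\{c/4,1/a\}\le-d'\le c/4.
\]
We shall make the curve $x=2-d(r)$ attracting. Define increasing functions $\Lambda_i$ by
\[
\Lambda_1(\la)=A\,(\la-7+w_*),\qquad\Lambda_2(20-w(r))=\mu(r):=-A\,(d(r)+w(r)-w_*).
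\]
For $|x|\le3$ we have
\begin{equation}\label{eq:mu}
\Lambda_1(\la_1)-\mu=A\,(x-2+d),\qquad\frac{\mu'}A=|d'|+\frac1{ca^2}\ge\frac1{4a}.
\end{equation}
Let $E(s)=N(1+e^{-Ns})$ and $F_i'=\zeta\,\Lambda_i'\,E(\Lambda_i)$. For $\la>0$,
\[
\frac{F_i''}{F_i'}+F_i'=\frac{\zeta'}\zeta+\frac{\Lambda_i''}{\Lambda_i'}+\Lambda_i'\,\Big(\frac{E'}E+\zeta E\Big).
\]
Since $E'/E+E\ge N$, this is positive for $\la\ge1$ and large $N$. For $0<\la\le1$ we have $\Lambda_i\le-2\delta$, with $\delta>0$ independent of $N$. If $\zeta\ge e^{-\delta N}$, then $\zeta E\ge Ne^{\delta N}$. Otherwise $\zeta'/\zeta=(\log\zeta)^2\ge\delta^2N^2$. As $E'/E\ge-N$, condition \eqref{eq:F} holds for large $N$.

Define $r_N$ by $NA\,d(r_N)=10$, so that $N(r_*-r_N)\to10$, and put
\[
\Om=(-3,3)\times(1,r_N),\qquad\Gamma=\{NA\,|x-2|\le120,\ r=r_N\}.
\]
Let $\tau$ be the exit time from $\Om\cap\{w<19\}$. In this rectangle $\mu\le-Ad<0$ and, for large $N$,
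\[
cP=\zeta(\la_1)\,A\,a^{-2}E(\Lambda_1),\qquad\mu'E(\mu)\le Q\le2\mu'E(\mu).
\]
The positive function $z=|d'|\mu'a^2/A$ has $z(r_*)=1+1/(cA)\in[1,\frac54]$, and $e^5>64$. Hence, for large $N$,
\begin{equation}\label{eq:z}
e^{NAd/2}\ge32\max\{z,1/z\}\qquad\text{on }[r_3,r_N].
\end{equation}

Consider the functions
\[
b_1=r_4-r,\qquad b_2=-2-x,\qquad b_3=x-2+d/8,\qquad b_4=2-2d-x,
\]
which are non-positive at the starting point. We claim that $Lb_j\le0$ where $b_j>0$. This is clear for $j=1,2$. Where $b_3>0$ we have $\Lambda_1-\mu\ge Ad/2$, and so
\[
E(\Lambda_1)/E(\mu)\le e^{N\mu}+e^{-N(\Lambda_1-\mu)}\le2e^{-NAd/2}.
\]
By \eqref{eq:z}, $cP\le|d'|Q/16$, and then $Lb_3\le-|d'|Q/16+d''/8$. Where $b_4>0$ we have $d<5/2$, so $r>r_5$ and $\zeta(\la_1)=1$. Also $\Lambda_1-\mu\le-Ad$, so $E(\Lambda_1)/E(\mu)\ge e^{NAd}/2$. By \eqref{eq:z}, $cP\ge8|d'|Q$, and then
\[
Lb_4=2|d'|(P+Q)-cP-2d''\le-2|d'|Q-2d''.
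\]
Since $Q\to\infty$ uniformly with $N$, the claim follows.

For large $N$ we have $Le^{N\mu}\ge N\mu'Qe^{N\mu}\ge N^2\mu'^2$, and hence $\ee\int_0^\tau\mu'^2\,dt\le N^{-2}$. By the claim, $L\big((b_j)_+^2\big)\le2|\nabla b_j|^2$. For $j\ge2$, \eqref{eq:mu} gives $|\nabla b_j|^2\le a^{-2}+4d'^2\le20\mu'^2/A^2$. Therefore
\[
\ee\,(b_j)_+^2(X_\tau)\le40\,(NA)^{-2}\quad(j\ge2),\qquad\ee\,(b_1)_+^2(X_\tau)=O(N^{-2}).
\]
By Chebyshev's inequality, with probability at least $9/10$ the point $X_\tau$ is not on the side $w=19$ and satisfies $b_j\le100/(NA)$ for $j\ge2$. Such a point is not on the sides $x=\pm3$, so it lies in $\Gamma$. This proves (1).

For (2), use the coordinates $\xi=NA(x-2)$ and $s=N(r-r_*)$ on the square $|\xi|,|s|\le200$. For large $N$, on this square $a/A$ is close to $1$, $\mu'\le2$, and $|N\Lambda_1|,|N\mu|\le400$. So $N^{-2}L$ equals $\ptl_s^2+(A/a)^2\ptl_\xi^2$ plus first order terms bounded by an absolute constant, and $N^{-2}M_0a^{-2}\le1$. Harnack's inequality \cite[Thm.~8.20]{gt} gives (2).

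\smallskip
\emph{The case $n=3$.} Put $\bar r=5/c$, $A=a(4/c)$ and $\ell=(100\ga cA)^{-1}$. We let $r_3\to\infty$ with $k$ fixed. Then $c\asymp r_3^{1-2\ga}$ and $r_5\asymp r_3$, so the three quantities
\[
cr_5,\qquad\ell\asymp c^{\ga-1},\qquad w(1/(4c))/\ell\asymp c^{\ga-1}
\]
tend to zero. We fix $r_3$ making them very small. Let $F_1'=N\zeta$ for $\la\le7$, and continue $e^{F_1}$ as a smooth convex function which is affine for $\la\ge7+\ell/4$. Then \eqref{eq:F} holds, and $F_1'\le4/\ell$ for $\la\ge7+\ell/2$. Put
\[
\Om=\{|x|<3,\ 1<r<4/c,\ \la_1<7+\ell\},\qquad\Gamma=\ptl\Om\cap\{\la_1=7+\ell,\ cr\ge1/2\},
\]
and let $\tau$ be the exit time from $\Om\cap\{r>r_2\}$.

We first estimate $\mathcal{J}=\ee\int_0^\tau cH\,dt$. The radial function $V$ with $V'=\frac c2\min\{1,a(r_5)^2/a^2\}$ has oscillation at most $cr_5$. It satisfies $LV\ge0$, and $LV\ge cH$ for $r<r_5$. So the time spent in $\{r<r_5\}$ contributes at most $cr_5$ to $\mathcal{J}$.

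For $r_5\le r\le4/c$ we have $\la_1\ge1$ and $cH\le2\ga c/r\le\ga c^2A^2a^{-2}$. Since $n=3$, we have $L\la_1=F_1'|\nabla\la_1|^2$. So the function $\la_1/N+(\la_1-7)_+^2$ is $L$-subharmonic, and its image under $L$ is at least $|\nabla\la_1|^2\ge a^{-2}$ where $\la_1\ge1$. We conclude that, for large $N$,
\[
\mathcal{J}\le cr_5+\ga c^2A^2\,(15/N+\ell^2)\le10^{-3}.
\]

The function $b=cr-x$ satisfies $Lb=2cH$ and $|\nabla b|^2=c^2+a^{-2}\le cH+a^{-2}$ on $\Om$. By \eqref{eq:basic} and the inequalities of Markov and Doob, the probability that $b(X_t)$ moves by more than $1/4$ before time $\tau$ is at most $16\mathcal{J}+128(\mathcal{J}+1/k)<1/5$. The probability of reaching the level $r_2$ is at most $1/100$. Outside these two events $|cr-x|\le3/2$ along the path, so $x>-3$. Whenever $x\ge2$ on the path, we have $cr\ge1/2$, hence $w\le\ell/10$ and $x\le2+2\ell$. So the path reaches neither $x=3$ nor $cr=4$, and it leaves through $\Gamma$. This proves (1).

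In the coordinates $\xi=(x-2)/\ell$ and $s=cr$, the arc $\Gamma$ lies in $[1,\frac{11}{10}]\times[\frac12,4]$. On the rectangle $(\frac23,2)\times(\frac14,5)$ we have $F_1'\le4/\ell$, and $ca\ell$ lies between two positive constants depending only on $\ga$. So $c^{-2}L$ equals $\ptl_s^2+(ca\ell)^{-2}\ptl_\xi^2$ plus first order terms bounded in terms of $\ga$, and $M_0(ca)^{-2}\le1$ if $\ell$ is small. Harnack's inequality gives (2).
\end{proof}

Because the base is a surface, the previous lemma gives an upper bound for all positive solutions, with no assumption on their size.

\begin{lem}\label{lem:three}
Let $m\ge10$, $k\ge10^4(m^2+M_0)$, $a(r_1)=100\,a(1)$ and $r_2>r_1$, and take the metric given by Lemma~\ref{lem:funnel}. Let $U>0$ be smooth, with $|LU|\le M_0a^{-2}U$ on $[-3,3]\times[1,\bar r)$. If $-1\le x_-<x_0<x_+\le1$ and $|x_\pm-x_0|\ge1/m$, then
\[
U(x_0,r_2)\le8C_1\big(U(x_-,r_1)+U(x_+,r_1)\big)+\epsilon_U,\qquad\epsilon_U=\frac{a(r_1)}{a(r_2)}\max_{|x|\le3}U(x,r_1).
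\]
\end{lem}

\begin{proof}
Write $LU=qU$. Start the diffusion at $(x_\pm,r_1)$ and stop it on leaving $\Om$. Let $\mathcal{G}$ be the event that it leaves through $\Gamma$, avoids the segment $I=\{x_0\}\times[1,r_2]$, and has $\int|q|\,dt\le\log2$.

Until the path reaches the level $r_4$, its coordinate $x$ is a martingale. By \eqref{eq:basic}, each of the following has probability at most $1/100$: $x$ moves by $1/m$ before that time; the path reaches the level $1$; $\int|q|\,dt>\log2$. Lemma~\ref{lem:funnel}(1) and the strong Markov property give $\mathbb{P}(\mathcal{G})\ge1/2$. Since $U(X_t)\exp(-\int_0^tq)$ is a positive martingale, we obtain
\begin{equation}\label{eq:hit}
U(x_\pm,r_1)\ge\tfrac14\min_YU
\end{equation}
for every compact set $Y\subset\overline\Om$ which is met by all the paths in $\mathcal{G}$.

Put $2t=U(x_0,r_2)-\epsilon_U$, and assume $t>0$. The function
\[
Z=U-\epsilon_U\,a(r_2)/a-t\,(1+1/a)
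\]
is negative for $r=r_1$ and positive at $(x_0,r_2)$. By \eqref{eq:super} we have $(L-q)Z\ge0$ and $(L-q)(1+1/a)<0$. So $Z/(1+1/a)$ has no positive interior maximum. It follows that the component of $\{Z>0\}$ in $\overline\Om\cap\{r\ge r_1\}$ containing $(x_0,r_2)$ reaches $\ptl\Om$. Thus there is an arc $Y\subset\overline\Om\cap\{r>r_1\}$, joining $(x_0,r_2)$ to a point $e\in\ptl\Om$, on which $U>t$.

If $e\in\Gamma$, then $U\ge t/C_1$ on $\Gamma$, and \eqref{eq:hit} applied to $\Gamma$ gives the result. Otherwise $e$ lies in one of the two arcs of $\ptl\Om$ between $(x_0,1)$ and $\Gamma$, say in the one containing $(x_-,1)$. Then $(x_0,1)$, $(x_-,1)$, $e$ and $\Gamma$ appear in this cyclic order. Therefore $I\cup Y$ meets every path in $\overline\Om$ from $(x_-,1)$ to $\Gamma$. The segment $\{x_-\}\times[1,r_1]$ misses $I\cup Y$. So every path in $\mathcal{G}$ from $(x_-,r_1)$ meets $Y$, and \eqref{eq:hit} gives $U(x_-,r_1)\ge t/4$.
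\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
Let $v_i$ be the images of the vertices of $\Sigma'$, and $p_i$ the barycentric coordinates of $p$. Using the Poisson kernel of $B_R$, we replace $\alpha$ and $\beta$ by smooth positive measures on $S=\ptl B_R$ with the same values on harmonic functions. We may assume $o\in K$. The harmonic measures $\omega_z$ of the points $z\in K$ form a $C^2$-compact family of positive densities. Applying Lemma~\ref{lem:neck} to a fine net in this family, we get a neck, an integer $m$, and functions $\theta_i$ with
\begin{equation}\label{eq:theta}
|\omega_z(\theta_i)-v_i(z)|<\eps'\qquad(z\in K),
\end{equation}
where $\eps'>0$ is as small as we wish. The passage from the net to $K$ is possible because $\theta_i>0$ and nearby densities have ratio close to $1$. Choose $h$ equal to $dx^2+|dy|^2$ on the neck.

By uniform continuity, there are finitely many points $y_l\in T$ and strictly positive smooth functions $\varphi_l$ on $T$ such that, on the neck,
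\[
\beta(x,y)\le2\sum_l\beta(x,y_l)\,\varphi_l(y),\qquad\sum_l\alpha(x,y_l)\,\varphi_l(y)\le2\,\alpha(x,y).
\]
It suffices to add a small constant to each function of a fine partition of unity. Let $M_0>0$ satisfy $\sum_i|\ptl_{y_i}^2\varphi_l|\le M_0\varphi_l$ for all $l$. We now choose, in this order, $k$ large, $r_1$ as in Lemma~\ref{lem:three}, $r_2\ge r_1+1$ large, and the metric of Lemma~\ref{lem:funnel}. We put $R'=R+\bar r$.

Let $u>0$ be harmonic on $B_{R'}$, and write $u_r=u(r,\cdot)$. We have $u(o)\le C\alpha(u)$, with $C$ independent of $k$. By Lemma~\ref{lem:transport}, for large $k$,
\begin{equation}\label{eq:ab}
\beta(u)\le\beta(u_{r_2})+\alpha(u),\qquad\alpha(u_r)\le2\,\alpha(u)\quad(r\le r_2).
\end{equation}
The functions $U_l=\int_Tu\,\varphi_l\,dy$ satisfy $LU_l=-\sum_ih_i^{-2}\int_Tu\,\ptl_{y_i}^2\varphi_l\,dy$. Since $h_i\ge a$, Lemma~\ref{lem:three} applies to them. By Harnack's inequality in $B_{R+r_1+1}$, whose metric does not depend on $r_2$, the errors $\epsilon_{U_l}$ are arbitrarily small multiples of $\alpha(u)$ when $r_2$ is large. Using Lemma~\ref{lem:neck}(3), and the fact that each interval occurs at most twice among the $I_{j\pm2}$, we get
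\begin{align*}
\int_\nk u_{r_2}\,d\beta&\le2\sum_{l,j}\max_{I_j}U_l(\cdot,r_2)\int_{I_j}\beta(x,y_l)\,dx\\
&\le32\,C_1\sum_{l,j,\pm}\int_{I_{j\pm2}}U_l(x,r_1)\,\alpha(x,y_l)\,dx+\alpha(u)
\le128\,C_1\,\alpha(u_{r_1})+\alpha(u).
\end{align*}
Outside $\nk$ we have $\beta\le2\alpha$. Together with \eqref{eq:ab}, this proves (1) with $C_0=256\,C_1+6$.

For (2), let $\tilde v_i$ be the harmonic function on $B_{R'}$ with boundary values $\theta_i$. Then $0<\tilde v_i\le\max\theta_i$ and $\sum p_i\tilde v_i=1$. Regard $\theta_i$ as a function independent of $r$ on the shell $1\le r\le\bar r$. On the neck it depends only on $y$, so $|\Delta\theta_i|\le Ca^{-2}$ on the whole shell, with $C$ depending only on $\theta_i$ and $h$. By \eqref{eq:super} and the maximum principle,
\[
|\tilde v_i-\theta_i|\le C\,a(1)/a(r)\qquad(1\le r\le\bar r).
\]
We use this at $r=r_2$, together with Lemma~\ref{lem:transport} for the densities $\omega_z$ and \eqref{eq:theta}. For $k$ and then $r_2$ large, we obtain $|\tilde v_i-v_i|<2\eps'$ on $K$.

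The functions $1+(1-2\eps')(\tilde v_i-\tilde v_i(o))$ belong to $\pp(\bar B_{R'})$. They define an affine map $\Phi''$ with $\Phi''(p)=1$, which is within $O(\eps')$ of $\Phi$ on $K$. Let $\Psi$ be an injective affine map from $\Sigma'$ to the smooth harmonic functions on $\bar B_{R'}$ vanishing at $o$, with $\Psi(p)=0$. Then $\Phi'=\Phi''+t\Psi$ is injective for all but finitely many $t$, and it has the required properties for a suitable small $t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We saw in Section~2 that (2) implies (1). Conversely, write $\Sigma$ as the inverse limit of simplices $\Sigma_j$, $j\ge1$, where we may take $\Sigma_1$ to be a point. The projections $q_j:\Sigma\to\Sigma_j$ are onto. Consider the pairs of non-zero positive measures on $\rr^n$ having finite support in $\mathbb{Q}^n$ and rational masses. List them in a sequence $(\alpha_j,\beta_j)$ in which every pair appears infinitely often.

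We construct admissible balls $\bar B_{R_j}$ and injective affine maps $\Phi_j:\Sigma_j\to\pp(\bar B_{R_j})$ with $\Phi_j(q_j\sg_0)=1$. We start with $\Phi_1=1$ on any admissible ball, for instance one of very negative constant curvature. Given $\Phi_j$, choose a closed concentric ball $K_j\subset B_{R_j}$, of radius at least $R_j-1$, and $\delta_j\in(0,1]$ with
\[
\max_{K_j}|\Phi_j(\sg)-\Phi_j(\sg')|\ge\delta_j\,|\sg-\sg'|_1.
\]
Here $|\cdot|_1$ is the $\ell^1$ distance in barycentric coordinates. We apply Proposition~\ref{prop:step} to $\Phi_j\circ\pi_j$ and $p=q_{j+1}\sg_0$, with $K=K_j$ and $\eps=2^{-j}\min_{l\le j}\delta_l$. We use the pair $(\alpha_j,\beta_j)$ if it satisfies the hypotheses. If it does not, we take for $\beta$ the unit mass at $o$, and $\alpha=2\beta$. This defines $R_{j+1}$ and $\Phi_{j+1}$.

The union $M$ of these balls is $\rr^n$ with a metric $dr^2+g_r$. So it is a Cartan--Hadamard manifold, and $\sec<-\kappa(r)$. The maps $\Phi_j\circ q_j$ converge, uniformly on $\Sigma$ and on compact subsets of $M$, to a continuous affine map $\Phi:\Sigma\to\pp(M)$ with $\Phi(\sg_0)=1$. We have
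\[
\max_{K_j}|\Phi(\sg)-\Phi(\sg')|\ge\delta_j\,\big(|q_j\sg-q_j\sg'|_1-2^{2-j}\big).
\]
Affine maps between simplices do not increase $|\cdot|_1$, so $|q_j\sg-q_j\sg'|_1$ is non-decreasing in $j$. Hence $\Phi$ is injective.

It remains to prove that $\Phi$ is onto. Suppose that a pair in our list satisfies $\beta<\alpha$ on the compact set $\Phi(\Sigma)$. Then it satisfies the same inequality on $\Phi_j(\Sigma_j)$ for all large $j$, so it was used at some step. Adding small masses at $o$ and approximating, we conclude that, for all non-negative measures with finite support,
\begin{equation}\label{eq:dual}
\beta\le\alpha\ \text{ on }\Phi(\Sigma)\quad\Longrightarrow\quad\beta\le C_0\,\alpha\ \text{ on }\pp(M).
\end{equation}

Let $u\in\pp(M)$, and let $F\subset M$ be a finite set containing $o$. The restrictions to $F$ of the functions $t\,\Phi(\sg)$, $t\ge0$, form a closed convex cone in $\rr^F$. We claim that this cone meets the box $\{f:u/C_0\le f\le u\}$. Otherwise some signed measure $\alpha-\beta$ on $F$, with $\alpha,\beta\ge0$ of disjoint supports, is non-negative on the cone and negative on the box. Its maximum on the box is $\alpha(u)-\beta(u)/C_0$, and this contradicts \eqref{eq:dual}.

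Letting $F$ increase to a dense set, and using the compactness of $[1/C_0,1]\times\Sigma$, we find $t>0$ and $\sg\in\Sigma$ with $t\,\Phi(\sg)\le u$ on $M$. If $u$ is an extreme point of $\pp(M)$, this forces $u=\Phi(\sg)$. So the compact convex set $\Phi(\Sigma)$ contains all the extreme points of $\pp(M)$. By the Krein--Milman theorem, $\Phi(\Sigma)=\pp(M)$.
\end{proof}

\begin{remark}
For $n\ge4$, the two warping functions squeeze the diffusion into an arbitrarily small region of the base, where its curvature plays no role. For $n=3$ there is only one warping function. It brings the paths to a mutual distance comparable to $r$, and the bound on $r^2\kappa(r)$ is what gives a uniform Harnack inequality at that scale.
\end{remark}

\section{The Martin boundary}

In this section $n$ and $\kappa$ are as in Theorem~\ref{thm:main}. For $n\ge4$ we may take $\kappa\equiv1$, or a function of arbitrarily fast growth. We denote by $\mathcal{H}(M)$ the ordered vector space spanned by the positive harmonic functions.

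\begin{cor}\label{cor:transfer}
Let $M'$ be any connected Riemannian manifold, of any dimension and not necessarily complete. There are a Cartan--Hadamard manifold $M^n$ with $\sec<-\kappa(r)$ and a linear order isomorphism $\mathcal{H}(M')\to\mathcal{H}(M)$ fixing the constants. It restricts to an isometry between the spaces of bounded harmonic functions.
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:main} to $\Sigma=\pp(M')$ and $\sg_0=1$, and extend $\Phi$ linearly. The supremum norm of $u$ is the least $t$ with $-t\le u\le t$, so it is preserved.
\end{proof}

A Cartan--Hadamard manifold of dimension $n\ge3$ is hyperbolic, and so it has a Green function $G$. We recall three facts from Martin's theory \cite{Mar}, \cite{Anc2}. The limits of $G(\cdot,x)/G(o,x)$, as $x\to\infty$, lie in $\pp(M)$. They include all the extreme points, which form the minimal Martin boundary. If $\nu$ is the measure on this boundary representing $1$, called the harmonic measure, then the bounded harmonic functions are identified with $L^\infty(\nu)$.

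\begin{cor}\label{cor:polish}
Let $Z$ be a Polish space and $\nu$ a Borel probability measure on $Z$. There is a Cartan--Hadamard manifold $M^n$ with $\sec<-\kappa(r)$ whose minimal Martin boundary is homeomorphic to $Z$, with harmonic measure $\nu$.
\end{cor}

\begin{proof}
By a theorem of Choquet and Haydon \cite{Hay}, every non-empty Polish space is homeomorphic to the set of extreme points of a metrizable simplex $\Sigma$. Take as $\sg_0$ the barycenter of $\nu$.
\end{proof}

If $Z$ has $d$ points and $\nu$ charges exactly $b$ of them, we get

\begin{cor}
For all integers $1\le b\le d$ there is a Cartan--Hadamard manifold $M^n$ with $\sec<-\kappa(r)$ such that $\dim\mathcal{H}(M)=d$ and the space of bounded harmonic functions has dimension $b$.
\end{cor}

Finally, we return to capacity. Let $K\subset M$ be a compact set with smooth boundary and equilibrium potential $u_K$. Then $u_K=\int G(\cdot,z)\,d\mu_K(z)$, where the measure $\mu_K=|\nabla u_K|\,dA$ on $\ptl K$ has total mass $\cp(K)$; see \cite{Gri}, \cite{HPR}.

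\begin{cor}
For every $d\ge1$ there are a Cartan--Hadamard manifold $M^n$ with $\sec<-\kappa(r)$ and linearly independent positive harmonic functions $v_1,\dots,v_d$ such that, for every compact set $K$ with smooth boundary,
\[
\limsup_{x\to\infty}\frac{u_K(x)}{G(o,x)}=\max_i\mu_K(v_i),\qquad
\liminf_{x\to\infty}\frac{u_K(x)}{G(o,x)}=\min_i\mu_K(v_i),
\]
and $\cp(K)$ is the arithmetic mean of the numbers $\mu_K(v_i)$.
\end{cor}

\begin{proof}
Let $\Sigma$ be a simplex with $d$ vertices, $\sg_0$ its barycenter, and $v_i$ the images of the vertices. Every limit value of $u_K/G(o,\cdot)$ at infinity is $\mu_K(v)$ for some $v\in\pp(M)$, and every $v_i$ occurs. The last assertion follows from $\frac1d\sum v_i=1$.
\end{proof}

\end{document}
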